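\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}
\usepackage[margin=1.3in]{geometry}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\loc}{loc}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fp}{\mathfrak{p}}
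\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\hyp}{\textup{($\Sha$)}}

\title[Defining integrality in Galois extensions]{Defining integrality in Galois extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the problem of defining integrality by a first-order formula in an infinite Galois extension $L$ of a number field. Assuming that Tate--Shafarevich groups of elliptic curves are finite, we prove that integrality at a prime is definable whenever the local field of $L$ at that prime is not algebraically closed. When this condition holds uniformly, the ring of integers of $L$ is definable. The results apply to many fields over which every norm equation is soluble, so that the method of Robinson, Rumely, Videla and Shlapentokh gives no information.
\end{abstract}

\maketitle
\tableofcontents

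\section{Introduction}

Which fields of algebraic numbers can recognise their own integers? We shall interpret this question in terms of first-order definability in the language of rings.

Let $K$ be a number field and let $L/K$ be a Galois extension, usually of infinite degree. For a prime $\fp$ of $K$, put
$$\OO_{L,\fp}=\{x\in L: |x|_v\leq 1 \text{ for every place } v \text{ of } L \text{ above } \fp\}.$$
The intersection of these rings is the ring of integers $\OO_L$. One would like to know when $\OO_{L,\fp}$ and $\OO_L$ are definable in $L$; see \cite[Question~1.1]{Shl18}. The main reason is that such definitions carry undecidability results from rings, where they are easier to obtain, to fields.

For number fields the problem was solved by J.~Robinson \cite{Rob49}, \cite{Rob59}, and uniformly by Rumely \cite{Rum80}. Infinite extensions were treated by Videla \cite{Vid00}, Fukuzaki \cite{Fuk12} and Shlapentokh \cite{Shl18}. All these authors use the Hasse principle for norm equations or quadratic forms. This requires the field to be \emph{$q$-bounded} for some prime $q$, which roughly means that its local degrees are not divisible by $q^\infty$. If $L$ contains all roots of unity, for instance, then every norm equation over $L$ is soluble and the method breaks down. Shlapentokh suggested in \cite[\S2.1]{Shl18} that $q$-boundedness, or a similar condition, is necessary for $\OO_L$ to be definable.

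Our main results are conditional on the following standard conjecture.
\begin{quote}
\hyp\quad \emph{Every elliptic curve over a number field has finite Tate--Shafarevich group.}
\end{quote}
We do not know how to avoid it. (The bibliography of \cite{ER26} lists a work whose title asserts this finiteness. We have not examined that work, and we keep \hyp\ as a hypothesis.) Here is a sample of what it yields.

\begin{theorem}\label{thm:sample}
Assume \hyp. Let $L$ be a Galois extension of a number field $K$ and let $\fp$ be a prime of $K$.
\begin{enumerate}
\item If $\Gal(L/K)$ is pronilpotent, or solvable of finite derived length, or if $L/K$ is tamely ramified at $\fp$, then $\OO_{L,\fp}$ is definable in $L$.
\item If $L/K$ is unramified or abelian, then $\OO_L$ is definable in $L$.
\end{enumerate}
\end{theorem}

The general criterion is local. For a finite place $v$ of $L$, let $L_v$ be the union of the completions at $v$ of the number fields contained in $L$. If $v$ lies above $\fp$, then $L_v$ is a Galois extension of $K_\fp$ whose isomorphism class depends only on $\fp$. We denote it by $L_\fp$. Our main result is the following.

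\begin{theorem}\label{thm:local}
Assume \hyp. Let $L$ be a Galois extension of a number field $K$, and let $\fp$ be a prime of $K$ such that $L_\fp$ is not algebraically closed. Then $\OO_{L,\fp}$ is definable in $L$.

Moreover, some Diophantine subset of $L$ lies between $\OO_{L,\fp}$ and one of its non-zero ideals. If $\fp$ has finite ramification index in $L$, then $\OO_{L,\fp}$ itself is Diophantine.
\end{theorem}

No condition is placed on the residue field or on the value group. Among criteria which involve only $L_\fp$, this one is optimal, as the field $L=\overline{\QQ}$ shows. Our definitions are uniform enough to treat all primes at once.

\begin{theorem}\label{thm:global}
Assume \hyp. Let $L$ be a Galois extension of a number field $K$. Suppose that there is an integer $n$ such that, for every prime $\fp$ of $K$, the field $L_\fp$ has a proper extension of degree at most $n$. Then $\OO_L$ is definable in $L$ without parameters.
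\end{theorem}

Every $q$-bounded Galois extension satisfies this hypothesis. So do many fields which are not $q$-bounded for any $q$, such as those generated by the torsion points of a non-zero abelian variety. Hence \hyp\ is incompatible with the necessity of $q$-boundedness. Applications to undecidability are given in \S\ref{sec:examples}. We also obtain a restriction on algebraic fields with a tame theory.

\begin{corollary}
Assume \hyp. Let $L$ be a Galois extension of a number field. If the theory of $L$ is stable or simple, then every $L_\fp$ is algebraically closed.
\end{corollary}

Indeed, if $\fp$ lies above $p$ and $\OO_{L,\fp}$ is definable, then the chain of ideals $p^i\OO_{L,\fp}$ witnesses the strict order property.

The proofs replace norm varieties by curves of genus one. To see why these can detect a valuation, consider the curve
$$(1-ay^2)(1-bz^2)=\varepsilon,$$
where $\varepsilon$ is very small at $v$. At any $L_v$-point one of the two factors is small, so $a$ or $b$ is a square in $L_v$. This obstruction survives when the residue field is algebraically closed. The difficulty is to produce global points when the obstruction vanishes.

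For this we follow Swinnerton-Dyer's method \cite{CTSSD98}, in the form developed for Kummer varieties in \cite{SSD05} and \cite{HS16}: one twists until a Selmer group is so small that \hyp\ and a parity argument force a point. The use of small Selmer groups to impose Diophantine conditions on valuations comes from the pole parity formula in OpenAI's work on Hilbert's tenth problem over $\QQ$ \cite{OAI26}. For an earlier use of \hyp\ in that subject, see \cite{MR10}. Quadratic twists do not suffice for Theorem \ref{thm:local}, since $L_\fp$ may have no extension of even degree. We therefore carry out the method at an arbitrary prime $\ell$, using the dihedral twists of Mazur and Rubin \cite{MR07}. The outcome is Theorem \ref{thm:points}, which splits one torsor over $\ell$ related fields simultaneously.

We leave the following question open, even for the maximal nilpotent extension of $\QQ$.

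\begin{question}
Suppose that no $L_\fp$ is algebraically closed. Is $\OO_L$ definable in $L$?
\end{question}

The paper is arranged as follows. The descent is carried out in \S\ref{sec:descent}. We use it in \S\ref{sec:nbhd} to construct a bounded Diophantine neighbourhood of zero. Theorems \ref{thm:local} and \ref{thm:global} are deduced in \S\ref{sec:proofs}. In \S\ref{sec:examples} we check their hypotheses for various fields and prove Theorem \ref{thm:sample}.

\subsection*{Notation}
Definitions may use parameters from the field, unless we say otherwise. \emph{Diophantine} means existentially definable. The absolute Galois group of a field $F$ is $G_F$. Every $p$-adic absolute value is normalised to extend the usual one on $\QQ_p$.

Let $P$ be a non-empty finite set of primes of a number field contained in $L$. For $x\in L$ we put $\|x\|_P=\max|x|_v$, where $v$ runs over the places of $L$ above $P$, and we let $\OO_{L,P}=\{x\in L:\|x\|_P\leq 1\}$. A subset $B\subset L$ is a \emph{bounded neighbourhood at $P$} if there are $c,c'>0$ with
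$$\{x\in L:\|x\|_P\leq c\}\subset B\subset\{x\in L:\|x\|_P\leq c'\}.$$

\section{Points on torsors over dihedral extensions}\label{sec:descent}

In \S\ref{sec:twists} we recall what we need about cyclic twists, mostly from \cite{MR07} and \cite{KMR13}. The existence theorem for points is proved in \S\ref{sec:simultaneous}.

\subsection{Twists and Selmer structures}\label{sec:twists}
Fix a prime $\ell$. Put $\ell^*=\ell$ if $\ell$ is odd and $\ell^*=4$ if $\ell=2$. Let $\zeta$ be a primitive $\ell$th root of unity and let $\lambda=1-\zeta$. Let $E$ be an elliptic curve over a number field $F$ containing $\zeta$, and put $T=E[\ell]$. For $a\in F^*$ and a rational point $m\in T$, we write $a\otimes m\in H^1(F,T)$ for the product of $m$ with the Kummer character $G_F\to\ZZ/\ell\ZZ$ of $a$. We use the same notation over completions of $F$.

For $k\in F^*$, let $E^k$ be the twist of $E\otimes\ZZ[\zeta]$ by the Kummer character of $k$. Then $E^k[\lambda]=T$. If $M=F(k^{1/\ell})$ differs from $F$, then $E^k$ is the kernel of the trace map $\Res_{M/F}E\to E$, and
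\begin{equation}\label{eq:intersection}
T=E\cap E^k \quad\text{inside } \Res_{M/F}E;
\end{equation}
see \cite[\S3, Rem.~4.2]{MR07}. For a place $v$ and $k\in F_v^*$, let $W_v(k)\subset H^1(F_v,T)$ be the image of $E^k(F_v)/\lambda E^k(F_v)$. It depends only on the field $F_v(k^{1/\ell})$, and $W_v(1)$ is the usual Kummer image for $E$.

Each $H^1(F_v,T)$ carries a canonical quadratic form inducing the Tate pairing \cite{PR12}. A \emph{Selmer structure} $\mathcal W$ is a choice of Lagrangian subspace $\mathcal W_v$ at every place, equal to $H^1_{\mathrm{ur}}(F_v,T)$ for almost all $v$. By \cite[Thm.~3.9]{KMR13}, the Selmer groups of two such structures satisfy
\begin{equation}\label{eq:parity}
\dim\Sel(\mathcal W)-\dim\Sel(\mathcal W')\equiv\sum_v\dim \mathcal W_v/(\mathcal W_v\cap\mathcal W'_v)\pmod 2.
\end{equation}
We call a prime $\fq\nmid\ell$ \emph{auxiliary} if $E$ has good reduction at $\fq$ and Frobenius acts on $T$ as a transvection, i.e.~as an element of order $\ell$.

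\begin{lemma}\label{lem:conditions}
The subspaces $W_v(k)$ are Lagrangian and have the following properties.
\begin{enumerate}
\item Let $v\nmid\ell$ be a prime of good reduction. Then $\dim W_v(k)=\dim E(F_v)[\ell]$. If $\ell\mid v(k)$ then $W_v(k)=H^1_{\mathrm{ur}}(F_v,T)$. Otherwise $W_v(k)\cap H^1_{\mathrm{ur}}(F_v,T)=0$.
\item If $v$ is auxiliary, then $W_v(k)$ is the same line for all $k$ with $\ell\nmid v(k)$. We call it the \emph{ramified line}.
\item If $E[\ell^*]\subset E(F_v)$, then $k\otimes m\in W_v(k)$ for all $m\in T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For everything except (3), see \cite[Prop.~4.4, \S5]{MR07} and \cite[Lem.~3.7, \S5]{KMR13}. In (3), note that $\lambda^2$ divides $\ell^*$. Hence $G_{F_v}$ acts on $E^k[\lambda^2]$ through the Kummer character of $k$. If $\lambda m'=m$, then $(\zeta^i-1)m'=-im$. The image of $m\in E^k(F_v)$ in $H^1(F_v,T)$ is therefore $\pm k\otimes m$.
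\end{proof}

\begin{lemma}\label{lem:step}
Let $\mathcal W$ be a Selmer structure which is unramified at an auxiliary prime $\fq$. Let $\mathcal W'$ be obtained by imposing the ramified line at $\fq$ instead. If $\loc_\fq$ is non-zero on $\Sel(\mathcal W)$, then $\Sel(\mathcal W')$ is its kernel, which has codimension one. Otherwise $\Sel(\mathcal W')$ contains $\Sel(\mathcal W)$ with codimension one.
\end{lemma}
\begin{proof}
Both groups lie between the Selmer groups with the strict and the relaxed condition at $\fq$. By Poitou--Tate duality, the dimensions of the latter two differ by one. By \eqref{eq:parity}, the groups $\Sel(\mathcal W)$ and $\Sel(\mathcal W')$ are distinct. So one of them is the strict group and the other is the relaxed group.
\end{proof}

The next lemma is our source of rational points.

\begin{lemma}\label{lem:point}
Assume \hyp. Let $F'/F$ be a quadratic extension with $E(F')[\ell]=0$. Let $k\in F'^*$ be an element which is not an $\ell$th power, and which has norm $1$ over $F$ if $\ell$ is odd. If $\Sel_\lambda(E^k/F')$ is spanned by a non-zero class $\alpha$, then $\alpha$ vanishes in $H^1(F'(k^{1/\ell}),E)$.
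\end{lemma}
\begin{proof}
Put $A=E^k$ and $M=F'(k^{1/\ell})$. The dimension of $\Sel_\lambda(A/F')$ is congruent modulo $2$ to the $\ZZ_\ell[\zeta]$-corank of $\Sel_{\ell^\infty}(A/F')$. For $\ell=2$ this follows from Cassels' alternating pairing \cite{Cas62}. For odd $\ell$ the extension $M/F$ is dihedral, and the congruence is a theorem of Mazur and Rubin \cite[\S6, App.~A]{MR07}.

As $A$ is an isogeny factor of $\Res_{M/F'}E$, its Tate--Shafarevich group is finite. Hence $A(F')$ is infinite. The non-zero group $A(F')/\lambda A(F')$ then fills the Selmer group, so $\alpha$ vanishes in $H^1(F',A)$. By \eqref{eq:intersection} it vanishes in $H^1(F',\Res_{M/F'}E)=H^1(M,E)$.
\end{proof}

\subsection{Simultaneous splitting}\label{sec:simultaneous}

\begin{theorem}\label{thm:points}
Assume \hyp. Let $E$ be an elliptic curve over a number field $F$ containing $\mu_{\ell^*}$, and let $C$ be the $E$-torsor attached to a class $\alpha\in H^1(F,T)$. Let $S$ be a finite set of places of $F$ containing the infinite places, the places above $\ell$ and the places of bad reduction, and let $S_0\subset S$. Let $F'/F$ be a quadratic extension with non-trivial automorphism $\sigma$, and let $b\in F'^*$ satisfy $b\,\sigma(b)=1$. Suppose that the following hold.
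\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\Gal(F'(T)/F')=\SL(T)$, the class $\alpha$ is non-zero over $F'$, and $\dim\Sel_\ell(E/F')$ is odd.
\item If $u\notin S_0$, then $C(F_u)\neq\emptyset$. If $u\in S_0$, then $u$ splits in $F'$, we have $E[\ell^*]\subset E(F_u)$, and $\alpha_u=a_u\otimes m_u$ for some $a_u\in F_u^*$ and $m_u\in T$.
\item The element $b$ is an $\ell$th power at each place of $F'$ above $S$. At every other place $v$ with $\ell\nmid v(b)$, we have $T\subset E(F'_v)$ and $\alpha_v=0$.
\end{enumerate}
Then there exists $k\in F'^*$ such that $C$ has a point over each of the fields
$$F'\big((kb^j)^{1/\ell}\big),\qquad j=0,\ldots,\ell-1.$$
\end{theorem}

\begin{proof}
\emph{Step 1: two Selmer groups.} Let $R$ be the set of places $v$ of $F'$, not above $S$, with $\ell\nmid v(b)$. Since $b\,\sigma(b)=1$, the involution $\sigma$ permutes $R$ without fixed points. Let $\Sigma$ consist of $R$ and the places above $S$. If $v$ and $\sigma v$ are the places above some $u\in S_0$, put $\kappa_v=a_u$ and $\kappa_{\sigma v}=a_u^{-1}$. For all other $v\in\Sigma$ put $\kappa_v=1$.

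We consider finite sets $Q$ of auxiliary primes of $F'$ which lie outside $\Sigma$ and are split over $F$. For odd $\ell$ we require $\sigma Q=Q$. For $j\in\{0,1\}$, let $\Sel_j(Q)\subset H^1(F',T)$ be defined by the condition $W_v(\kappa_vb^j)$ at $v\in\Sigma$, the ramified line at $v\in Q$, and the unramified condition elsewhere. By (b), (c) and Lemma \ref{lem:conditions}, both groups $\Sel_j(\emptyset)$ contain $\alpha$. All our sets $Q$ will satisfy $\alpha_\fq=0$ for $\fq\in Q$, so that $\alpha\in\Sel_j(Q)$.

\emph{Step 2: parities.} Compare $\Sel_j(\emptyset)$ with $\Sel_\ell(E/F')$ using \eqref{eq:parity}. The two places above any $u\in S_0$ contribute equally, a place in $R$ contributes $0$ or $2$, and no other place contributes. Thus $\dim\Sel_j(\emptyset)$ is odd.

Suppose that $\ell$ is odd, and denote the eigenspaces of $\sigma$ by superscripts $\pm$. Our local conditions are permuted by $\sigma$, because $W_v(x)=W_v(x^{-1})$. For a place $u$ of $F$, the eigenspaces in $\bigoplus_{v\mid u}H^1(F'_v,T)$ are orthogonal to each other. They are $H^1(F_u,T)$ and $H^1(F_u,T')$, where $T'$ is the twist of $T$ by $F'/F$. A $\sigma$-stable Lagrangian is the sum of a Lagrangian in each. Hence $\Sel_j(Q)^+$ and $\Sel_j(Q)^-$ come from Selmer structures over $F$ on $T$ and $T'$. The structures for $j=0$ and $j=1$ differ only below $R$, where the contributions to \eqref{eq:parity} equal $2$. It follows that, for $Q=\emptyset$, the dimensions of the four spaces
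\begin{equation}\label{eq:excess}
\Sel_j(Q)^+/\langle\alpha\rangle,\qquad \Sel_j(Q)^-\qquad (j=0,1)
\end{equation}
all have the same parity.

If $\ell=2$, we let \eqref{eq:excess} stand for the two spaces $\Sel_j(Q)/\langle\alpha\rangle$. For $Q=\emptyset$ these have even dimension.

\emph{Step 3: a supply of primes.} Let $(\,\cdot\,,\cdot\,)_v$ be the Hilbert symbol of order $\ell$, and consider the finite group
$$U=\{x\in F'^*/F'^{*\ell}:\ \ell\mid v(x)\text{ for all }v\notin\Sigma\}.$$
For odd $\ell$ put $U_1=U^-$. For $\ell=2$ the discriminant $\Delta$ of $E$ is a non-trivial element of $U$, and we let $U_1$ be a complement to $\langle\Delta\rangle$.

Let $V\subset H^1(F',T)$ be a finite-dimensional subspace, $\phi$ a linear form on $V$, and $\chi:U_1\to\mu_\ell$ a character. We claim that there are infinitely many auxiliary primes $\fq$, split over $F$, such that
\begin{equation}\label{eq:cheb}
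\ker(\loc_\fq|_V)=\ker\phi\qquad\text{and}\qquad(\pi_\fq,x)_\fq=\chi(x)\ \text{ for all }x\in U_1,
\end{equation}
where $\pi_\fq$ is a uniformiser.

Indeed, $T$ is an absolutely simple $\SL(T)$-module and $H^1(\SL(T),T)=0$. So the extension $N_V$ of $F'(T)$ cut out by $V$ has Galois group $\Hom(V,T)$. If $g\in\Gal(N_V/F')$ acts on $T$ as a transvection, then localisation at a prime with Frobenius $g$ is the map
$$V\to T/(g-1)T,\qquad c\mapsto c(g).$$
On multiplying $g$ by elements of $\Hom(V,T)$, we obtain every linear map from $V$ to this line. Next, $T$ has no coinvariants, so the maximal abelian subextension of $N_V/F'$ lies in $F'(T)$. For $\ell=2$ it is $F'(\sqrt\Delta)$. For odd $\ell$ we have $\Gal(F'(T)/F)=\SL(T)\times\langle\sigma\rangle$, so any class in $F'^*/F'^{*\ell}$ with an $\ell$th root in $F'(T)$ is fixed by $\sigma$. In both cases $N_V$ is linearly disjoint from $F'(U_1^{1/\ell})$ over $F'$. The claim follows from the Chebotarev density theorem, applied to primes of degree one.

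\emph{Step 4: lowering the Selmer groups.} We start from $Q=\emptyset$ and enlarge $Q$ repeatedly. Given $Q$, take $V=\Sel_0(Q)+\Sel_1(Q)$. A vector space is not a union of two proper subspaces. Hence there is a form $\phi$ on $V$ which kills $\alpha$ and is non-zero on each non-zero space in \eqref{eq:excess}; for odd $\ell$ one chooses it separately on $V^+$ and $V^-$. Pick a new prime $\fq\notin\Sigma$ satisfying \eqref{eq:cheb}, for a character $\chi$ to be specified in Step 5. Add $\fq$ to $Q$, together with $\sigma\fq$ if $\ell$ is odd.

Now apply Lemma \ref{lem:step}, over $F$ if $\ell$ is odd and over $F'$ if $\ell=2$. Each non-zero space in \eqref{eq:excess} loses one dimension, and each zero space gains one. Let $t\geq1$ be at least as large as all the initial dimensions and of the same parity as they are. After $t$ rounds we have
\begin{equation}\label{eq:small}
\Sel_0(Q)=\Sel_1(Q)=\langle\alpha\rangle.
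\end{equation}
The set $Q$ is non-empty, and has even cardinality if $\ell=2$.

\emph{Step 5: the twist.} For $x\in U$ put $\epsilon(x)=\prod_{v\in\Sigma}(\kappa_v,x)_v$. In the first round of Step 4, take $\chi$ with $\chi^2=\epsilon^{-1}|_{U_1}$ if $\ell$ is odd, and $\chi=\epsilon|_{U_1}$ if $\ell=2$. In all later rounds take $\chi=1$. For each chosen prime put $\kappa_\fq=\pi_\fq$, and for odd $\ell$ put $\kappa_{\sigma\fq}=\sigma(\pi_\fq)^{-1}$. Then
\begin{equation}\label{eq:reciprocity}
\prod_{v\in\Sigma\cup Q}(\kappa_v,x)_v=1\qquad\text{for all }x\in U.
\end{equation}
To check this for odd $\ell$, note that $(\kappa_{\sigma v},x)_{\sigma v}=(\kappa_v,\sigma x)_v^{-1}$. So the terms cancel in pairs when $x\in U^+$, and the product is $\epsilon(x)\chi(x)^2=1$ when $x\in U^-$, where $\chi$ is the first character. For $\ell=2$ the identity is clear on $U_1$. It holds for $\Delta$ because $\Delta$ is a square above $S_0$, is a non-square of even valuation at each prime of $Q$, and $\#Q$ is even.

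By class field theory, $F'^*/F'^{*\ell}$ is its own annihilator in the group of id\`eles modulo $\ell$th powers. Hence the annihilator of $U$ is the image of $F'^*\prod_{v\notin\Sigma}\OO_v^*$. Thus \eqref{eq:reciprocity} yields $k\in F'^*$ such that
\begin{itemize}
\item $k\in\kappa_vF_v'^{*\ell}$ for $v\in\Sigma$;
\item $v(k)\equiv v(\kappa_v)\bmod\ell$ for $v\in Q$;
\item $\ell\mid v(k)$ for all other $v$.
\end{itemize}
For odd $\ell$, the element $(k/\sigma k)^{(\ell+1)/2}$ has the same properties, so we may assume that $k$ has norm $1$.

No $kb^j$ is an $\ell$th power, as $Q\neq\emptyset$. For $v\in R$ and $1\leq j<\ell$ we have $W_v(b^j)=W_v(b)$. So Lemma \ref{lem:conditions} shows that $\Sel_\lambda(E^{kb^j}/F')$ equals $\Sel_0(Q)$ if $j=0$, and $\Sel_1(Q)$ if $1\leq j<\ell$. The theorem follows from \eqref{eq:small} and Lemma \ref{lem:point}.
\end{proof}

\section{Diophantine neighbourhoods of zero}\label{sec:nbhd}

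This section is devoted to the following statement. The bound on the length of the formula will be needed for Theorem \ref{thm:global}.

\begin{theorem}\label{thm:nbhd}
Assume \hyp. Let $L$ be a Galois extension of a number field $K$, and suppose that $L_\fp$ has a proper extension of degree at most $n$. Then there exist a finite extension $K_0$ of $K$ in $L$, a non-empty set $P$ of primes of $K_0$ above $\fp$, and a bounded neighbourhood $B\subset L$ at $P$ which is Diophantine. The length of an existential formula defining $B$ is bounded in terms of $n$ alone.
\end{theorem}

\subsection{The local obstruction}

\begin{lemma}\label{lem:tate}
Let $E$ be a Tate curve with parameter $q$ over a $p$-adic field $H_0$, with $E[\ell]\subset E(H_0)$. Let $m$ be the class of $q^{1/\ell}$, let $a\in H_0^*$, and let $C$ be the torsor attached to $a\otimes m$. Let $H/H_0$ be an algebraic extension with $a\notin H^{*\ell}$. Then for each $k\in H^*$ there is a $j$ such that $C$ has no point over $H((ka^j)^{1/\ell})$.
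\end{lemma}
\begin{proof}
The valuation gives a Galois-invariant homomorphism $E(\overline H_0)\to\QQ/v(q)\ZZ$, which sends $m$ to an element of order $\ell$. It kills all coboundaries. So $a$ is an $\ell$th power in every algebraic extension of $H_0$ over which $C$ has a point.

Suppose that $C$ has points over all the given fields. By Kummer theory, each $ka^j$ is then a non-trivial element of the subgroup $\langle a\rangle\subset H^*/H^{*\ell}$. But if $k\in\langle a\rangle$, then some $ka^j$ is trivial. This is a contradiction.
\end{proof}

\subsection{Choice of a torsor}
From now on $L$, $K$, $\fp$ and $n$ are as in Theorem \ref{thm:nbhd}.

\begin{proposition}\label{prop:data}
There exist a prime $\ell\leq n$, a number field $F_0\supset K(\mu_{\ell^*})$, a non-empty set $P_0$ of primes of $F_0$ above $\fp$, an element $a\in F_0^*$, an elliptic curve $E/F_0$ and a class $\alpha\in H^1(F_0,T)$ with the following properties. We write $L'=LF_0$, and $C$ for the torsor attached to $\alpha$.
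\begin{enumerate}
\item The degree $[L':L]$ is bounded in terms of $n$.
\item We have $\Gal(L'(T)/L')=\SL(T)$.
\item The curve $E$ has good or split multiplicative reduction everywhere. There are three primes $u_1,u_2,u_3\notin P_0$ of multiplicative reduction which split completely in $F_0(T)$.
\item At each $w\in P_0$, the curve $E$ is a Tate curve on which $E[\ell^*]$ is rational, and $\alpha_w=a\otimes m$ with $m$ as in Lemma \ref{lem:tate}. Moreover $a\notin L_v'^{*\ell}$ for every place $v$ of $L'$ above $P_0$.
\item The curve $C$ has a local point at every place outside $P_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first work locally. Passing to a Galois closure, we find an extension $H_1/L_\fp$ of degree at most $n!$ which has a cyclic extension of some prime degree $\ell\leq n$. The field $H_2=H_1(\mu_{\ell^*})$ contains an element $a_0$ which is not an $\ell$th power. This follows from Kummer theory, unless $\ell=2$ and $H_2\neq H_1$. In that case, if $H_2$ were quadratically closed, then taking norms would show that every sum of squares in $H_1$ is a square. This is false for $-1$.

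Put $H=H_2(a_0^{1/\ell})$. The polynomial $X^{\ell^2}-a_0$ is irreducible over $H_2$, so $H^*\neq H^{*\ell}$. Fix an embedding of $\overline\QQ$ in $\overline K_\fp$. By Krasner's lemma, $H=L_\fp(\gamma)$ for some $\gamma\in\overline\QQ$ of degree $[H:L_\fp]$ over $L$. The field $L_1=L(\gamma,\mu_{\ell^*})$ is dense in $H$, so it contains a non-zero element $a\notin H^{*\ell}$. Let $K_1=K(\gamma,\mu_{\ell^*},a)$, and let $w_1$ be the prime of $K_1$ given by our embedding. Then $L_1=LK_1$ is Galois over $K_1$, with local field $H$ at each place above $w_1$. Since $H\neq L_\fp$, there is some $\tau\in G_L\setminus G_{K_1}$.

Choose a prime $\fr\nmid\ell\fp$ of $K$ which splits completely in $K_1$, and a place $\bar\fr$ of $\overline\QQ$ above it. The primes $r_1$ and $r_2$ of $K_1$ below $\bar\fr$ and $\tau\bar\fr$ are distinct. By Hilbert's irreducibility theorem with weak approximation \cite{Eke90}, there is an elliptic curve $E/K_1$ with $\Gal(K_1(T)/K_1)=\SL(T)$ such that:
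\begin{itemize}
\item at $w_1$ and at three further primes, it is a Tate curve whose parameter is an $\ell^*$th power;
\item at $r_1$ it is a Tate curve whose parameter is a uniformiser;
\item at $r_2$ it has good reduction.
\end{itemize}
The prime $w_1$ splits completely in $K_1(T)$. Fix a prime $\tilde w$ above it, and let $m\in T$ be the class of $q^{1/\ell}$ at $\tilde w$. Choose $a'\in K_1(T)$ close to $a$ at $\tilde w$ and close to $1$ at all other primes above $w_1$, $r_1$ and $r_2$. Let $\alpha\in H^1(K_1,T)$ be the corestriction of $a'\otimes m$. Then $\alpha_{w_1}=a\otimes m$ and $\alpha_{r_1}=\alpha_{r_2}=0$.

There are finitely many primes $u\neq w_1$ at which $C$ has no local point, or $E$ has additive or non-split multiplicative reduction. They do not include $r_1$ or $r_2$. At each of them, both defects disappear over a local extension whose degree divides an integer $d$ depending only on $\ell$: adjoin $E[12\ell]$, split $\alpha$, and make an unramified quadratic extension. By weak approximation and Krasner's lemma there is an extension $F_0/K_1$ of degree $d$ such that:
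\begin{itemize}
\item all completions above each such $u$ are the local extension just described;
\item the primes $w_1$, $r_1$ and $r_2$ split completely;
\item some prime which is unramified in $K_1(T)$ is totally ramified.
\end{itemize}
Let $P_0$ be the set of primes above $w_1$. Then (1), (3), (4) and (5) hold, and $\Gal(F_0(T)/F_0)=\SL(T)$.

For (2) we use a commutator argument, of the kind which underlies the theorems of Weissauer and Haran on Hilbertian fields (see \cite{Har99}). Some element $g$ of the inertia group at $\bar\fr$ acts on $T$ as a transvection. The element $\tau g^{-1}\tau^{-1}$ lies in the inertia group at $\tau\bar\fr$, so acts trivially on $T$. Both elements belong to $G_{F_0}$. Their product also belongs to $G_L$, as $G_L$ is normal in $G_K$. So the image of $G_{L'}$ is a normal subgroup of $\SL(T)$ containing a transvection, and hence is all of $\SL(T)$.
\end{proof}

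We fix these data. The elements $b$ in Theorem \ref{thm:points} will be values of the following function.

\begin{lemma}\label{lem:beta}
There exist a finite set $S$ of places of $F_0$ and a function $\beta\in F_0(s)$, of degree bounded in terms of $\ell$, with the following properties. The set $S$ contains $P_0$, the infinite places, the places above $\ell$ and the places of bad reduction, and:
\begin{enumerate}
\item $\beta(0)=1$ and $\beta(s)\beta(-s)=1$;
\item $\beta(1)\in aF_{0,w}^{*\ell}$ for $w\in P_0$, and $\beta(1)\in F_{0,u}^{*\ell}$ for $u\in S\setminus P_0$;
\item if $F'/F_0$ is finite, $s\in F'$ is not a zero or pole of $\beta$, and $v$ is a place of $F'$ not above $S$ with $v(\beta(s))\neq0$, then $T\subset E(F'_v)$ and $\alpha_v=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be the extension of $F_0(T)$ cut out by $\alpha$. It is Galois over $F_0$, and its completions above $w\in P_0$ are $F_{0,w}(a^{1/\ell})$. The local norm of $a^{1/\ell}$ is $\pm a$, and $-1$ is an $\ell$th power in $F_0$. By weak approximation, $N/F_0$ therefore has a primitive element $\eta$ whose norm lies in $aF_{0,w}^{*\ell}$ for all $w\in P_0$. Let $f$ be the monic minimal polynomial of $(\eta+1)/(\eta-1)$. Then $f(-1)/f(1)$ is the norm of $\eta$.

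Choose $S$ so large that $f$ is integral, with separable reduction, outside $S$. Choose $x_0\in F_0$ close to $1$ at $P_0$ and close to $0$ at the other places of $S$, and put
$$\beta(s)=f(-x_0s)/f(x_0s).$$
Properties (1) and (2) are clear. In (3), the element $x_0s$ must be integral at $v$, and one of $\pm x_0s$ is a root of $f$ modulo $v$. By Hensel's lemma $N$ embeds in $F'_v$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nbhd}}
To an element $y\neq0,-1$ we attach a square root $s$ of $y/(y+1)$. Let $Y$ be the set of $y\in L'\setminus\{0,-1\}$ for which $\beta(s)\neq0,\infty$ and there exists $k\in L'(s)^*$ such that
\begin{equation}\label{eq:Y}
C\Big(L'\big(s,(k\beta(s)^j)^{1/\ell}\big)\Big)\neq\emptyset\qquad\text{for }j=0,\ldots,\ell-1.
\end{equation}
This does not depend on the choice of $s$, by Lemma \ref{lem:beta}(1).

The curve $C$ has a rational divisor of degree $\ell^2$, which embeds it in $\mathbb P^{\ell^2-1}$ as an intersection of quadrics. Condition \eqref{eq:Y} asks for unimodular zeros of these quadrics in $\ell$ \'etale $L'$-algebras of degree $2\ell$. Writing this out in a basis shows that $Y$ is Diophantine in $L'$, by a formula of length bounded in terms of $\ell$.

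By Hensel's lemma there is a $\delta>0$ such that the following hold for every finite $u\in S$, every algebraic extension $H$ of $F_{0,u}$ and every $y\in H^*$.
\begin{itemize}
\item If $|y|\leq\delta$, then $H(s)=H(\sqrt y)$ and $\beta(s)\in H(s)^{*\ell}$. We call such $y$ \emph{small}.
\item If $|y|\geq\delta^{-1}$, then $s\in H$ and $\beta(s)\in\beta(1)^{\pm1}H^{*\ell}$. We call such $y$ \emph{large}.
\end{itemize}

\begin{lemma}\label{lem:bounded}
No element of $Y$ is large at a place above $P_0$.
\end{lemma}
\begin{proof}
Suppose that $y$ is large at such a place $v$. Then $L'(s)$ embeds in $L'_v$, and $\beta(s)\in a^{\pm1}L_v'^{*\ell}$. So \eqref{eq:Y} contradicts Lemma \ref{lem:tate} and Proposition \ref{prop:data}(4).
\end{proof}

\begin{lemma}\label{lem:many}
Let $F$ be a finite extension of $F_0$ in $L'$, and let $v_*$ be a place of $F$ above $u_1$, $u_2$ or $u_3$. Suppose that $y\in F^*$ is a small square at each place above $P_0$, a small non-square at $v_*$, and large at all other finite places above $S$. Then $y\in Y$.
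\end{lemma}
\begin{proof}
The extension $F'=F(s)$ is quadratic. The place $v_*$ does not split in $F'$, but every other place above $S$ does; note that the infinite places of $F$ are complex. We apply Theorem \ref{thm:points} with $b=\beta(s)$, taking for its sets $S$ and $S_0$ the places of $F$ above $S$ and $P_0$. Conditions (b) and (c) follow from Proposition \ref{prop:data}, Lemma \ref{lem:beta} and the choice of $\delta$.

It remains to check (a). We have $\Gal(F(T)/F)=\SL(T)$, since $F\subset L'$. The place $v_*$ splits completely in $F(T)$ but not in $F'$, so $\Gal(F'(T)/F')=\SL(T)$. The class $\alpha$ is non-zero at the places of $F'$ above $P_0$.

The root number of $E/F'$ is $(-1)^r$, where $r$ is the number of places of $F'$ which are infinite or of split multiplicative reduction. These places come in conjugate pairs, apart from the one above $v_*$. So the root number is $-1$. By a theorem of T.~and V.~Dokchitser \cite[Thm.~1.2]{DD11}, under \hyp\ the root number of an elliptic curve over a number field determines the parity of its rank. Hence $E(F')$ has odd rank. As $E(F')[\ell]=0$ and $\Sha(E/F')[\ell]$ has even dimension \cite{Cas62}, the dimension of $\Sel_\ell(E/F')$ is odd.
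\end{proof}

We claim that
$$B'=\{y_1+y_2-y_3:\ y_1,y_2,y_3\in Y\}\subset L'$$
is a bounded neighbourhood at $P_0$. It is bounded by Lemma \ref{lem:bounded}. Let $p$ be the residue characteristic of $\fp$, and fix a power $e$ of $p$ with $|e^2|_p\leq\delta$. There is a $c>0$ such that, whenever $z$ lies in a $p$-adic field and $|z|\leq c$, the element $25e^2-z$ is a small square in that field.

Let $z\in L'$ satisfy $\|z\|_{P_0}\leq c$. Put $F=F_0(z)$, and choose a place $v_i$ of $F$ above each $u_i$. On the affine plane $y_1+y_2-y_3=z$ we impose the following open conditions.
\begin{itemize}
\item Above $P_0$, all three coordinates are small squares. The point $(9e^2,16e^2,25e^2-z)$ is an example.
\item At $v_i$, the coordinate $y_i$ is a small non-square and the other two are large.
\item At the remaining finite places above $S$, all three coordinates are large.
\end{itemize}
Each condition can be met locally, so by weak approximation they can be met simultaneously over $F$. Then $y_1,y_2,y_3\in Y$ by Lemma \ref{lem:many}. Hence $z\in B'$, which proves the claim.

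Finally, let $K_0=F_0\cap L$ and let $P$ be the set of primes of $K_0$ below $P_0$. Since $\Gal(L'/F_0)$ maps onto $\Gal(L/K_0)$, the places of $L$ above $P$ are exactly the restrictions of the places of $L'$ above $P_0$. So $B=B'\cap L$ is a bounded neighbourhood at $P$. Choosing a basis of $L'/L$ turns the formula for $B'$ into an existential formula for $B$. Its length is bounded in terms of $n$, by Proposition \ref{prop:data}(1). \qed

\section{Proofs of the main results}\label{sec:proofs}

We now pass from a bounded neighbourhood to the ring itself. In \S\S\ref{sec:nondiv}--\ref{sec:div}, let $P$ be a non-empty set of primes above $\fp$ in a finite extension $K_0$ of $K$ inside $L$. Let $B$ be a bounded neighbourhood at $P$, and let $p$ be the residue characteristic. It suffices to define from $B$ a non-zero $\OO_{L,P}$-submodule $I\subset L$ which is bounded for $\|\cdot\|_P$, because then
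\begin{equation}\label{eq:multiplier}
\OO_{L,P}=\{x\in L: xI\subset I\}.
\end{equation}
We distinguish two cases, according to the value group $\Gamma$ of $L_\fp$.

\subsection{Non-divisible value group}\label{sec:nondiv}
Here we adapt a formula used by Hong \cite{Hon14} for henselian fields.

\begin{lemma}\label{lem:nondiv}
Suppose that $\Gamma\neq\ell\Gamma$ for some prime $\ell$, and rescale $B$ so that $B\subset\OO_{L,P}$. Then there exists $\pi\in L$ such that
$$I=\{x\in L:\ y^\ell-y^{\ell-1}-\pi x^\ell\in B\text{ for some }y\in L\}$$
is a non-zero bounded $\OO_{L,P}$-module. If $\Gamma$ is discrete, we can arrange that $I=\OO_{L,P}$.
\end{lemma}
\begin{proof}
Choose a finite Galois extension $F/K$, with $K_0\subset F\subset L$, whose value group at $\fp$ is not contained in $\ell\Gamma$. If $\Gamma$ is discrete, let this value group be $\Gamma$ itself. Let $\pi\in F$ be a uniformiser at all primes above $\fp$. It is enough to show that $I=\{x:\|\pi x^\ell\|_P\leq1\}$.

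Let $x\in I$, with witness $y$, and suppose that $|\pi x^\ell|_v>1$ for some $v$ above $P$. Then $|y|_v^\ell=|\pi x^\ell|_v$, contrary to the choice of $\pi$. Conversely, suppose that $\|\pi x^\ell\|_P\leq1$. The inequality is then strict. By Hensel's lemma, $X^\ell-X^{\ell-1}-\pi x^\ell$ has a root in each completion of $F(x)$ above $P$. Any $y\in F(x)$ close enough to these roots shows that $x\in I$.
\end{proof}

\subsection{Divisible value group}\label{sec:div}

\begin{lemma}\label{lem:tame}
Let $\ell\neq p$ be a prime with $\Gamma=\ell\Gamma$. Then the residue field of $L_\fp$ contains $\mu_{\ell^\infty}$, and $L_\fp$ has no finite extension of degree divisible by $\ell$.
\end{lemma}
\begin{proof}
The tame inertia groups of the finite Galois subextensions of $L_\fp/K_\fp$ embed in the multiplicative group of the residue field. Their orders are divisible by arbitrarily high powers of $\ell$. This proves the first statement. Consequently, every finite extension of $L_\fp$ has residue degree prime to $\ell$. Its ramification index is prime to $\ell$ as well, and its defect is a power of $p$.
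\end{proof}

Assume for the rest of \S\ref{sec:div} that $\Gamma$ is divisible and that $H=L_\fp$ is not algebraically closed. By Lemma \ref{lem:tame}, the residue field of $H$ is algebraically closed and $G_H$ is a non-trivial pro-$p$ group. Hence $\mu_p\subset H$ and $H^*\neq H^{*p}$. It is known that valuations on a henselian field can be recovered from its $p$th powers, or from extensions with defect; see \cite{JK15} and \cite{KRS24}. We need an explicit version which can be transferred to $L$. Put
$$\cN=\{x\in H\setminus\{-1\}:1+x\notin H^{*p}\},\qquad\rho=\inf_{x\in\cN}|x|.$$

\begin{lemma}\label{lem:product}
We have $0<\rho<1$, and $\{xy:x,y\in\cN\}=\{z\in H:|z|>\rho^2\}$.
\end{lemma}
\begin{proof}
Hensel's lemma gives $\rho>0$. Every element of $H^*$ is a $p$th power times a principal unit, so $\rho<1$.

We next show that the infimum is not attained. Let $x\in\cN$ with $|x|<1$. Let $\theta_1,\ldots,\theta_p$ be the roots of $(1+X)^p-(1+x)$, with $\theta_1$ of least absolute value. Then $\prod_i|\theta_i|=|x|$. The fields $H$ and $\overline H$ have the same value group and residue field, so there is $y\in H$ with $|y-\theta_1|<|\theta_1|$. It follows that
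$$|(1+y)^p-(1+x)|=\prod_i|y-\theta_i|<|x|.$$
Thus $(1+x)(1+y)^{-p}-1$ is a smaller element of $\cN$. This proves the inclusion ``$\subset$''.

Suppose now that $|z|>\rho^2$ and that $z$ is not a product of two elements of $\cN$. Choose $x_1\in\cN$ such that $r=|x_1|$ satisfies $r<1$ and $r^2<|z|$. Put $\omega=\max(r,r^2/|z|)<1$. Choose $y\in\cN$ with $y\neq-z$, with $|y|\leq r$ and with $\omega|y|<\rho$. The element $x=z/y$ is not in $\cN$, so $1+x\in H^{*p}$. Define $x'\in\cN$ by $1+x'=(1+x)(1+x_1)$. As $|x|\geq|z|/r$, we have
$$|x'-x|\leq r\max(1,|x|)\leq\omega|x|.$$
Hence $y'=z/x'$ satisfies $|y'-y|\leq\omega|y|<\rho$. So $(1+y)/(1+y')$ is a $p$th power. But $y'\notin\cN$, so $1+y'$ is a $p$th power too. This contradicts $y\in\cN$.
\end{proof}

\begin{lemma}\label{lem:div}
If $B$ is definable in $L$, then so is $I=\{z\in L:\|z\|_P\leq\rho^2\}$.
\end{lemma}
\begin{proof}
Rescale $B$ so that $\|x\|_P<\rho^2$ for all $x\in B$. For $t,t'\in L^*$, let $D(t,t')$ be the statement that
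$$(y^p/t-1)(y'^p/t'-1)\in B\quad\text{for some }y,y'\in L.$$
We claim that $D(t,t')$ holds if and only if, at every place $v$ above $P$, at least one of $t$ and $t'$ is a $p$th power in $L_v$.

If $D(t,t')$ holds, then at each $v$ one of the two factors has absolute value less than $\rho$. This gives one implication. For the other, the space of places above $P$ is compact. So there is a number field $F\subset L$ containing $K_0(t,t')$ such that, in each completion of $F$ above $P$, one of $t$ and $t'$ is a $p$th power. Choose $y,y'\in F$ so that, in each of these completions, one of them is close to the relevant $p$th root and the other is close to $0$. This proves the claim.

The set $\cN$ is open and $L$ is dense in each $L_v$. By Lemma \ref{lem:product}, we therefore have $z\in I$ if and only if $D(1+x,1+z/x)$ holds for all $x\in L\setminus\{0,-1,-z\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
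Let $K_0$, $P$ and $B$ be given by Theorem \ref{thm:nbhd}. Let $g_1,\ldots,g_h$ represent the left cosets of $\Gal(L/K_0)$ in $\Gal(L/K)$. Each $g_iB$ is a Diophantine bounded neighbourhood at $g_iP$. Since $\Gal(L/K)$ acts transitively on the places above $\fp$, the set $\bigcap_ig_iB$ is a Diophantine bounded neighbourhood at $\{\fp\}$. After rescaling, it lies between $\OO_{L,\fp}$ and a non-zero ideal. The other assertions follow from \eqref{eq:multiplier} and Lemmas \ref{lem:nondiv} and \ref{lem:div}. \qed

\subsection{Proof of Theorem \ref{thm:global}}
Let $\fp$ have residue characteristic $p>n$. Then $L_\fp$ has a finite extension of degree divisible by some prime $\ell\leq n$, so $\Gamma\neq\ell\Gamma$ by Lemma \ref{lem:tame}. Theorem \ref{thm:nbhd}, Lemma \ref{lem:nondiv} and \eqref{eq:multiplier} now define a ring $\OO_{L,P}$, with $P$ above $\fp$, by a formula of length bounded in terms of $n$. The same formula, with other parameters, defines all conjugates of this ring. For the finitely many primes with $p\leq n$ we use Theorem \ref{thm:local}.

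We obtain finitely many parameter-free formulas $\varphi_i(x;\mathbf t)$ with the following property. For each finite place $v$ of $L$, there are $i$ and $\mathbf t$ such that $\varphi_i(L;\mathbf t)=\OO_{L,P}$ for some $P$ which contains the prime below $v$.

To remove the parameters we use a variant of a device of J.~Robinson \cite{Rob49}. Call a subset $R\subset L$ \emph{good} if it is a subring and every element of $L$ is a quotient $x/y$ with $x,y\in R$ and $xR+yR=R$. This is a first-order condition on $R$. A good ring contains $\OO_L$: if $x/y$ is an algebraic integer, then $y$ divides a power of $x$ in $R$, so $y$ is a unit. Each $\OO_{L,P}$ is good, being a union of semi-local Dedekind domains. Hence $\OO_L$ is the intersection of all good sets of the form $\varphi_i(L;\mathbf t)$. This is a definition without parameters. \qed

\section{Examples and applications}\label{sec:examples}

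We finish by verifying the local hypotheses for some familiar fields. We use the fact that the wild inertia subgroup of $G_{K_\fp}$ is a free pro-$p$ group of infinite rank \cite[\S VII.5]{NSW08}.

\subsection{Nilpotent, solvable and tame extensions}
The following proposition and Theorem \ref{thm:local} give Theorem \ref{thm:sample}(1).

\begin{proposition}
In each case of Theorem \ref{thm:sample}(1), the field $L_\fp$ is not algebraically closed.
\end{proposition}
\begin{proof}
Otherwise $G_{K_\fp}$ embeds in $\Gal(L/K)$. Wild inertia is non-trivial and has infinite derived length, which rules out the tame and the solvable case. For a prime $\ell\nmid p(\mathrm N\fp-1)$ and a uniformiser $\pi$, the Galois group of $X^\ell-\pi$ over $K_\fp$ is not nilpotent. This rules out the remaining case.
\end{proof}

\begin{example}
Let $L$ be the maximal metabelian extension of $\QQ$. It contains all roots of all rational numbers. So each $L_p$ has divisible value group and algebraically closed residue field, and its finite extensions have $p$-power degree. Our definition of $\OO_{L,p}$ uses descent at $\ell=p$, followed by Lemma \ref{lem:div}.
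\end{example}

\subsection{Rings of integers}
The next result contains Theorem \ref{thm:sample}(2).

\begin{theorem}\label{thm:examples}
Assume \hyp. Let $L/K$ be a Galois extension of one of the following kinds:
\begin{enumerate}
\item every prime of $K$ has finite ramification index in $L$;
\item $L/K$ is abelian;
\item $L\subset K(A_{\mathrm{tors}})$ for an abelian variety $A$ over $K$.
\end{enumerate}
Then $L$ satisfies the hypothesis of Theorem \ref{thm:global}. Hence $\OO_L$ is definable in $L$ without parameters.
\end{theorem}
\begin{proof}
It suffices to show that no $L_\fp$ is algebraically closed, and that almost all $L_\fp$ have a value group which is not $2$-divisible. This is clear in case (1). In case (2), the group $G_{K_\fp}$ is not abelian, and the tame ramification index at $\fp$ divides $\mathrm N\fp-1$.

Consider case (3), and let $g=\dim A$. At a prime of good reduction, inertia acts on $A_{\mathrm{tors}}$ through a closed subgroup of $\mathrm{GL}_{2g}(\ZZ_p)$. Such a group has an open pro-$p$ subgroup, so the tame ramification index is finite. At an arbitrary prime, wild inertia acts on the prime-to-$p$ torsion through a finite quotient, by the semistable reduction theorem. Its image in $\Gal(L/K)$ is thus topologically finitely generated, so $L_\fp$ is not algebraically closed.
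\end{proof}

\subsection{Undecidability}
When Theorem \ref{thm:global} applies, undecidability passes from $\OO_L$ to $L$. For recent results on the rings, see \cite{MRS26} and \cite{Spr26}. We record a consequence of a classical theorem of J.~Robinson \cite{Rob62}: if a totally real algebraic field $L$ contains $\cos(2\pi/m)$ for infinitely many $m$, then $\ZZ$ is definable in $\OO_L$.

\begin{corollary}
Assume \hyp. Let $L$ be a totally real field which satisfies the hypothesis of Theorem \ref{thm:global} and contains $\cos(2\pi/m)$ for infinitely many $m$. Then $\ZZ$ is definable in $L$, and the theory of $L$ is undecidable.
\end{corollary}

By Theorem \ref{thm:examples}, this applies to the maximal totally real subfield of $K^{\mathrm{ab}}$ for every totally real number field $K$.

\subsection{The role of the local hypothesis}

\begin{example}
Every definable subset of $\overline\QQ$ is finite or cofinite. So Theorem \ref{thm:local} fails for $L=\overline\QQ$, all of whose local fields are algebraically closed.
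\end{example}

\begin{example}
It is not enough that $L$ itself has extensions of small degree. Let $L$ be the field of all totally real numbers. Its theory is decidable \cite{FHV94}, whereas that of $\OO_L$ is not \cite{Rob62}. So $\OO_L$ is not definable in $L$, as noted in \cite[\S2.1]{Shl18}. Here again every $L_p$ is algebraically closed, by weak approximation.
\end{example}

\end{document}
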